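\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\bs}{\backslash}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{On the dimension of hyperbolic reflection groups with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gam$ be a discrete group of finite covolume generated by reflections of hyperbolic $n$-space. We show that $n \leq 39$, with no assumption on arithmeticity or on the number of ends. The previous bound for groups with cusps, proved by Prokhorov and Khovanskii in 1986, was $n \leq 995$. The main step is to show that, for arbitrary lattices, the area of the mirrors per unit volume decays exponentially with $n$. It also follows that for $n \geq 40$ the quotient of any lattice by its reflection subgroup contains a nonabelian free group.
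\end{abstract}


\section{Introduction}\label{sec:intro}


Let $\HH^n$ be real hyperbolic $n$-space and $\Gam < \Isom(\HH^n)$ a lattice. If $\Gam$ is generated by reflections, then $\Gam \bs \HH^n$ is a Coxeter polytope of finite volume, and its ends are its ideal vertices. Our main result bounds the dimension of such a polytope.


\begin{thm}\label{thm:main}
For $n \geq 40$, no lattice in $\Isom(\HH^n)$ is generated by reflections. Equivalently, $\HH^n$ contains no Coxeter polytope of finite volume.
\end{thm}


Examples are known for $n \leq 19$ and $n = 21$ \cite{Vinberg-survey, Borcherds}. Vinberg proved that there are none for $n \geq 30$ that are compact, and none that are arithmetic \cite{Vinberg}. For right-angled polytopes, Dufour showed that $n \leq 12$ \cite{Dufour}. Much less was known for general polytopes with ends. Prokhorov \cite{Prokhorov}, using a theorem of Khovanskii \cite{Khovanskii}, excluded $n \geq 996$, and to our knowledge this has not been improved. The general bounds of Vinberg and Prokhorov descend from Nikulin's estimate for the average complexity of the faces of a polytope \cite{Nikulin}. Our proof does not use that estimate, nor any of the results above, nor the classification of Coxeter diagrams.

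Our starting point is a dimension bound of another kind. Stover proved that the arithmetic rank one orbifolds with a given positive number of ends lie in finitely many commensurability classes, and that an arithmetic hyperbolic $n$-orbifold cannot have exactly one end once $n \geq 30$ \cite{Stover}. The one-ended examples for $n \leq 9$ that he quotes come from reflection groups. His argument rests on the growth of a mass formula with the dimension, and so it says nothing about nonarithmetic lattices. We do not bound the number of ends here. Instead we find, for the reflection problem, a substitute for the mass formula that holds for every lattice.

To state it we need some notation. A \emph{mirror} of $\Gam$ is the fixed hyperplane of a reflection in $\Gam$. Let $\Gam_0$ be a torsion-free normal subgroup of finite index and set $Y = \Gam_0 \bs \HH^n$. The \emph{mirror density} of $\Gam$ is
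\begin{equation}\label{eq:density}
\mu(\Gam) = \frac{2 \area(\textrm{image in $Y$ of the mirrors of $\Gam$})}{\vol(Y)},
\end{equation}
where area means $(n-1)$-dimensional volume. This does not depend on $\Gam_0$. For the reflection group of a polytope $P$ it equals $\area(\partial P) / \vol(P)$. Let $\mu_n$ be the supremum of $\mu(\Gam)$ over all lattices in $\Isom(\HH^n)$.


\begin{thm}\label{thm:density}
For every $n \geq 40$ we have $\mu_n \leq 50 \cdot (0.87)^{n - 40}$.
\end{thm}


On the other hand, a hyperbolic polytope has large boundary compared with its volume. Playing these two facts against each other gives the following, which contains Theorem \ref{thm:main}.


\begin{thm}\label{thm:quotient}
Let $\Gam$ be a lattice in $\Isom(\HH^n)$, $n \geq 40$, and let $W$ be the subgroup generated by the reflections in $\Gam$. Then $\Gam / W$ contains a nonabelian free group.
\end{thm}


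The idea behind Theorem \ref{thm:density} is as follows. If $\mu(\Gam)$ is not small, a typical point $x$ has exponentially many mirrors within a fixed distance. In high dimension one expects the directions from $x$ to two of them to be almost perpendicular. For a suitable choice of the distance, the two mirrors would then bound a wedge around $x$ with angle strictly between $\pi / 3$ and $\pi / 2$. Such angles occur only between nonadjacent mirrors of a dihedral group of order at least $10$, and these pairs are far outweighed by the adjacent pairs in the same group.

We make this precise with positive definite kernels, following the linear programming method of Delsarte, Goethals, and Seidel \cite{DGS}; see \cite{Cohn--Zhao} for its use on sphere packings of $\HH^n$. Mirrors can be arbitrarily close together, so the usual hypothesis of that method fails at individual points. We recover it after averaging over $x$ and summing over each dihedral group. Upper bounds for the ratio of area to volume go back to Miyamoto \cite{Miyamoto} when the hypersurfaces are disjoint. That Coxeter polytopes are thin in an average sense was used, in fixed dimension and for other purposes, by Fisher and Hurtado \cite{Fisher--Hurtado} and Raimbault \cite{Raimbault}.

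In $\S$\ref{sec:mirrors} we set up the averages, and in $\S$\ref{sec:pairs} we show that for suitable kernels only perpendicular pairs of mirrors can contribute positively. In $\S$\ref{sec:density} we bound $\mu_{32}$ using a cubic kernel and bound $\mu_n$ in terms of $\mu_{n-1}$ using a linear one, which proves Theorem \ref{thm:density}. The lower bound for $\mu(\Gam)$, and with it Theorems \ref{thm:main} and \ref{thm:quotient}, is proved in $\S$\ref{sec:chambers}.


\section{Mirrors of lattices}\label{sec:mirrors}


We use \cite{Ratcliffe} and \cite{Vinberg-survey} for standard facts about lattices and reflection groups. Throughout, $n \geq 4$.


\subsection{Hyperplanes seen from a point}\label{subsec:hyperplanes}


Realize $\HH^n$ as a sheet of the hyperboloid $\ip{x}{x} = -1$ in $\R^{n, 1}$. Let $H$ be a hyperplane and $x \notin H$. Let $e_H$ be the unit normal vector of $H$ whose sign is chosen so that
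\[
s_H(x) = \ip{e_H}{x} = \sinh d(x, H)
\]
is positive. The gradient of $s_H$ at $x$ is $p_H = e_H + s_H x \in T_x \HH^n$. For two hyperplanes, set $c_{H H'}(x) = \ip{e_H}{e_{H'}}$. Then
\begin{equation}\label{eq:gram}
\ip{p_H}{p_{H'}} = c_{H H'} + s_H s_{H'}, \qquad |p_H|^2 = 1 + s_H^2.
\end{equation}
The absolute value of $c_{H H'}$ does not depend on $x$. It equals $|\cos \alpha|$ if $H$ and $H'$ meet at angle $\alpha$, and it is at least $1$ if they are disjoint.


\subsection{Averages}\label{subsec:averages}


Fix a lattice $\Gam$, and let $\Gam_0$ and $Y$ be as in $\S$\ref{sec:intro}. Sums over $H$ or $H'$ always run over the mirrors of $\Gam$. For a $\Gam_0$-invariant function $f$ on $\HH^n$, let $\E f$ be its average over $Y$. The following lemma controls the ends of $Y$, and it is the only place where we need to look at them.


\begin{lem}\label{lem:integrable}
Fix $r > 0$, and let $N_r(x)$ be the number of mirrors within distance $r$ of $x$. Then $\E N_r^2 < \infty$.
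\end{lem}


\begin{pf}
The mirrors are locally finite, so $N_r$ is bounded on compact sets. Consider a cusp, placed at $\infty$ in the upper half-space, and a horoball there that is precisely invariant under its stabilizer $\Gam_\infty$. If $x$ has sufficiently large height $h$, every mirror within distance $r$ of $x$ meets this horoball, and is therefore a mirror of the crystallographic group $\Gam_\infty$. The mirrors of $\Gam_\infty$ form finitely many parallel families, each with positive minimal spacing. Hence $N_r(x) = O(h)$. The lemma follows since $\int^\infty h^{2 - n}\, dh$ converges.
\end{pf}


We will repeatedly \emph{unfold} averages. Suppose that $\Gam_0$ acts on a countable set of objects $X$, and that $f_X$ is an equivariant family of functions with $\E \sum_X |f_X| < \infty$. Then the integral of $\sum_X f_X$ over $Y$ is the sum, over representatives $X$ of the orbits, of the integral of $f_X$ over $\Lam_X \bs \HH^n$. Here and below, $\Lam_X$ is the stabilizer of $X$ in $\Gam_0$.

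In normal coordinates about a hyperplane, the volume element is $\cosh^{n - 1}(r)\, dr$ times the area element, on each of the two sides. Unfolding and setting $s = \sinh r$, we get
\begin{equation}\label{eq:first-moment}
\E \sum_H \varphi(s_H) = \mu(\Gam) \int_0^\infty \varphi(s) (1 + s^2)^{\frac{n - 2}{2}}\, ds
\end{equation}
for every bounded measurable $\varphi$ of bounded support.

In particular, Lemma \ref{lem:integrable} shows that $\mu(\Gam)$ is finite, so $\Lam_H \bs H$ has finite area for every mirror $H$. The stabilizer of $H$ in $\Gam$ therefore acts on $H \cong \HH^{n - 1}$ as a lattice $\Gam_H$, which contains $\Lam_H$ with finite index. If $H'$ is a mirror perpendicular to $H$, then the reflection in $H'$ preserves $H$, so $H \cap H'$ is a mirror of $\Gam_H$. This will allow an induction on the dimension.


\section{Pairs of mirrors}\label{sec:pairs}


Set $k = (n - 3) / 2$. Fix a compact interval $I \subset (0, \infty)$ and a continuous function $F(s, s', c)$ on $I \times I \times \R$. For hyperplanes $H$ and $H'$, define
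\[
F_{H H'}(x) = F \big( s_H(x), s_{H'}(x), c_{H H'}(x) \big)
\]
if both $s_H(x)$ and $s_{H'}(x)$ lie in $I$, and $F_{H H'}(x) = 0$ otherwise. These functions are uniformly bounded by \eqref{eq:gram}. Hence $\E \sum_{H, H'} |F_{H H'}|$ is finite by Lemma \ref{lem:integrable}.

We usually suppress $s$ and $s'$ and write $F(c)$. The Gram determinant of the two gradients is
\[
D(c) = (1 + s^2)(1 + s'^2) - (c + s s')^2 = 1 - c^2 + s^2 + s'^2 - 2 c s s',
\]
which is positive for $|c| < 1$. Let $D_+ = \max(D, 0)$ and
\[
K(c) = \int_I \int_I F(c) D_+(c)^k\, ds\, ds'.
\]


\begin{lem}\label{lem:one-pair}
Let $H \neq H'$ be mirrors, $c = |c_{H H'}|$, and $\Lam$ a subgroup of finite index in the stabilizer in $\Gam_0$ of the ordered pair $(H, H')$. Then
\[
\int_{\Lam \bs \HH^n} F_{H H'} = w \cdot \big( K(c) + K(-c) \big),
\]
where $0 < w < \infty$ does not depend on $F$. If $H$ and $H'$ meet at angle $\alpha$, then
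\[
w = \frac{2 \vol\big(\Lam \bs (H \cap H')\big)}{\sin^{n - 2} \alpha}.
\]
\end{lem}


\begin{pf}
Choose unit normals $e, e'$ with $\ip{e}{e'} = c$. After passing to a subgroup of finite index we may assume that $\Lam$ fixes them. We push the volume of $\Lam \bs \HH^n$ forward under the map
\[
x \mapsto (s, s') = (\ip{e}{x}, \ip{e'}{x}) \in \R^2,
\]
allowing for the moment both signs of $s$ and $s'$. The Jacobian of this map is $D(c)^{1/2}$.

If $c < 1$, the map is onto. Its fiber over $(s, s')$ is a translate of $H \cap H'$ dilated by the factor $(D(c) / (1 - c^2))^{1/2}$. By the coarea formula, the pushforward is
\[
\vol\big(\Lam \bs (H \cap H')\big) (1 - c^2)^{-\frac{n - 2}{2}} D(c)^k\, ds\, ds'.
\]

If $c > 1$, the image is one of the two components of $\{D(c) \geq 0\}$, and these are interchanged by $(s, s') \mapsto (-s, -s')$. The fibers are spheres of dimension $n - 2$ and radius $(D(c) / (c^2 - 1))^{1/2}$. The pushforward is thus a positive multiple of $D(c)^k\, ds\, ds'$ on the image.

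If $c = 1$, use upper half-space coordinates $(z_1, \dots, z_{n - 1}, h)$ in which $s = z_1 / h$ and $s' = (z_1 - 1) / h$. The image is the half-plane $s > s'$, and the volume element is
\[
(s - s')^{n - 3}\, ds\, ds'\, dz_2 \cdots dz_{n - 1} = D(1)^k\, ds\, ds'\, dz_2 \cdots dz_{n - 1}.
\]
Since $\Lam$ acts isometrically on the coordinates $(z_2, \dots, z_{n - 1})$, the conclusion is the same as for $c > 1$.

Now $c_{H H'} = c$ where $s s' > 0$ and $c_{H H'} = -c$ where $s s' < 0$, and $D$ is unchanged when $s'$ and $c$ both change sign. The integral of $F_{H H'} D_+^k$ over the whole plane is therefore $2 K(c) + 2 K(-c)$, and for $c \geq 1$ the image accounts for half of it. This gives the formula, with $w \in (0, \infty]$. Finiteness of $w$ is clear for $c > 1$, and for $c \leq 1$ it follows from Lemma \ref{lem:integrable} by taking $F = 1$.
\end{pf}


The same argument with $F = 1$, summed over all pairs, shows that the codimension two intersections of mirrors have finite total volume in $Y$.

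We now use the fact that mirrors come in dihedral groups. Call $F$ \emph{admissible} if $I \subset [0.31, \infty)$ and the following hold for all $s, s' \in I$:
\begin{enumerate}
\item[(A1)] $F(c) \leq 1$ for $|c| \leq \frac12$;
\item[(A2)] $F(c) D_+(c)^k + F(-c) D_+(-c)^k \leq 0$ for $c \geq \frac12$;
\item[(A3)] $F(c) D(c)^k + F(-c) D(-c)^k \leq -\frac{1}{20} D(-c)^k$ for $\frac45 \leq c < 1$.
\end{enumerate}


\begin{prop}\label{prop:pairs}
Let $n \geq 32$ and let $\Gam$ be a lattice in $\Isom(\HH^n)$. There is a real number $\mu^\perp$, with $0 \leq \mu^\perp \leq \mu_{n - 1}$, such that for every admissible $F$,
\[
\E \sum_{H \neq H'} F_{H H'} \leq \mu(\Gam)\, \mu^\perp K(0).
\]
\end{prop}


\begin{pf}
We divide the ordered pairs $(H, H')$ into three classes and unfold each.

\medskip

\noindent
\textbf{Disjoint pairs}. Here $|c_{H H'}| \geq 1$, so every orbit contributes a nonpositive amount by Lemma \ref{lem:one-pair} and (A2).

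\medskip

\noindent
\textbf{Perpendicular pairs}. By Lemma \ref{lem:one-pair}, these contribute $4 K(0) v / \vol(Y)$, where $v < \infty$ is the sum of $\vol(\Lam_{(H, H')} \bs (H \cap H'))$ over the orbits of such pairs. For fixed $H$, the traces $H \cap H'$ are distinct mirrors of the lattice $\Gam_H$. By \eqref{eq:density}, their total volume in $\Lam_H \bs H$ is at most $\frac12 \mu_{n - 1} \area(\Lam_H \bs H)$. Summing over the orbits of $H$ gives
\[
v \leq \tfrac14 \mu_{n - 1}\, \mu(\Gam) \vol(Y).
\]
So the contribution is $\mu(\Gam) \mu^\perp K(0)$, with $\mu^\perp$ as in the statement.

\medskip

\noindent
\textbf{Oblique pairs}. We group these according to $Z = H \cap H'$. The reflections of $\Gam$ that fix $Z$ pointwise generate a finite dihedral group. Hence there are $m$ mirrors through $Z$ for some $m$, and consecutive ones meet at angle $\pi / m$. Put $c_j = \cos(j \pi / m)$, and for $|c| < 1$ put
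\[
Q(c) = \frac{D(c)}{1 - c^2} = 1 + \frac{s^2 + s'^2 - 2 c s s'}{1 - c^2}.
\]
A subgroup of finite index in $\Lam_Z$ preserves each of the $m$ mirrors. By Lemma \ref{lem:one-pair}, the contribution of the orbit of $Z$ is therefore a positive multiple of the integral over $I \times I$ of
\[
\Sigma_m = \sum_{\substack{0 < j < m \\ j \neq m / 2}} \frac{F(c_j) Q(c_j)^k}{\sin(j \pi / m)}.
\]
We claim that $\Sigma_m \leq 0$. If $c_j \geq \frac12$, the terms indexed by $j$ and $m - j$ have nonpositive sum by (A2). This proves the claim for $m \leq 4$, so suppose that $m \geq 5$.

Note that $Q(-c)$ is increasing for $0 \leq c < 1$ and that $Q(c) \leq Q(-|c|)$. There are at most $m / 3 + 1 \leq 8 m / 15$ indices with $|c_j| < \frac12$. By (A1), their terms have sum at most
\[
\frac{8 m}{15} \cdot \frac{2}{\sqrt 3}\, Q(-\tfrac12)^k < 0.62\, m\, Q(-\tfrac12)^k.
\]
Next, $z = s^2 + s'^2 + s s'$ is at least $0.288$, so
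\[
\frac{Q(-\frac45)}{Q(-\frac12)} \geq \frac{1 + 25 z / 9}{1 + 4 z / 3} \geq \frac{1.8}{1.384} > 1.3.
\]
We have $k \geq 14.5$, so $1.3^k > 44$. Since $c_1 > \frac45$, condition (A3) shows that the terms indexed by $1$ and $m - 1$ have sum at most
\[
-\frac{1}{20} \cdot \frac{m}{\pi}\, Q(-\tfrac45)^k < -0.7\, m\, Q(-\tfrac12)^k.
\]
The remaining terms pair off by (A2). This proves the claim and the proposition.
\end{pf}


To check admissibility we will use the following identity. If $c > 0$ and $D(c) > 0$, then
\begin{equation}\label{eq:ratio}
\frac{D(-c)}{D(c)} = \frac{1 + \omega}{1 - \omega} \geq e^{2 \omega}, \qquad \omega = \frac{2 c s s'}{1 + s^2 + s'^2 - c^2}.
\end{equation}
The values of $c$ in question form an interval containing $(0, 1)$, and $\omega$ increases with $c$ on that interval.


\section{The density of mirrors}\label{sec:density}


Throughout this section, $N(x)$ is the number of mirrors with $s_H(x) \in I$, and sums at the point $x$ are taken over these mirrors. We write $\mu = \mu(\Gam)$, which we may assume is positive, and
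\[
\nu = \int_I (1 + s^2)^{\frac{n - 2}{2}}\, ds.
\]
Thus $\E N = \mu \nu$ by \eqref{eq:first-moment}.


\subsection{Dimension thirty-two}\label{subsec:base}


\begin{prop}\label{prop:base}
We have $\mu_{32} \leq 290$.
\end{prop}


\begin{pf}
Here $k = 14.5$. Let $I$ be the set of $s$ for which $\tau = s / \sqrt{1 + s^2}$ lies in $[0.3, 0.4]$. Then $I \subset [0.31, \infty)$. Put
\[
\sigma = \frac{s s'}{\sqrt{(1 + s^2)(1 + s'^2)}}, \qquad y = \frac{c}{\sqrt{(1 + s^2)(1 + s'^2)}}.
\]
We have $0.09 \leq \sigma \leq 0.16$, and $y \geq 0.84\, c$ for $c \geq 0$. In these variables, \eqref{eq:ratio} reads $\omega = 2 \sigma y / (1 - \sigma^2 - y^2)$. Define $F = f(\sigma + y)$, where
\[
f(t) = (t + 0.25)(t - 0.09)(t - 0.16) = t^3 - 0.0481\, t + 0.0036.
\]
Since $f(\sigma) \leq 0$, we have $K(0) \leq 0$.

We check that $F$ is admissible. For $|c| < 1$ we have $|\sigma + y| < 1$, and $f \leq f(1) = 0.9555$ on $[-1, 1]$. This gives (A1). If $\frac45 \leq c < 1$, then $y \geq 0.672$, so
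\[
F(-c) \leq f(-0.512) < -0.1, \qquad \left( \frac{D(c)}{D(-c)} \right)^k \leq e^{-4 k \sigma y} < e^{-3.5} < 0.04.
\]
This gives (A3).

For (A2), let $c \geq \frac12$. Then $y \geq 0.42$, so $F(-c) = f(\sigma - y) < 0$, and there is nothing to prove unless $D(c) > 0$. In that case it suffices by \eqref{eq:ratio} to show that $\log L(\sigma, y) \leq 2 k \omega$, where
\[
L(\sigma, y) = \frac{f(\sigma + y)}{|f(\sigma - y)|} = \prod_{f(\zeta) = 0} \frac{y + (\sigma - \zeta)}{y - (\sigma - \zeta)}.
\]
The derivative of $\log L$ with respect to $y$ is
\[
-\sum_{f(\zeta) = 0} \frac{2 (\sigma - \zeta)}{y^2 - (\sigma - \zeta)^2}.
\]
This is negative: only $\zeta = 0.16$ can contribute positively, and it is outweighed by $\zeta = -0.25$. Since $\omega$ increases with $y$, it is enough to treat $y = 0.42$. There
\[
2 k \omega \geq \frac{58 \cdot 0.42\, \sigma}{1 - 0.09^2 - 0.42^2} > 29.8\, \sigma, \qquad L = \frac{(\sigma + 0.67)(\sigma + 0.33)(\sigma + 0.26)}{(0.17 - \sigma)(0.51 - \sigma)(0.58 - \sigma)}.
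\]
On $[0.09, 0.16]$ the function $\log L$ is convex, since its second derivative exceeds $0.08^{-2} - 3 \cdot 0.35^{-2}$. So we need only compare the two sides at the endpoints:
\[
\log L(0.09, 0.42) < \log 7 < 29.8 \cdot 0.09,
\]
\[
\log L(0.16, 0.42) = \log 116.2 < 4.76 < 29.8 \cdot 0.16.
\]
This proves (A2).

By \eqref{eq:gram}, $F_{H H'} = f(t_{H H'})$, where $t_{H H'}$ is the inner product of the unit vectors $p_H / |p_H|$ and $p_{H'} / |p_{H'}|$ in $T_x \HH^{32}$. The polynomials $t$ and $t^3 - \frac{3}{34} t$ are the Gegenbauer polynomials of degrees $1$ and $3$ for the unit sphere in $\R^{32}$. By the addition formula, each has nonnegative sum over all ordered pairs from any finite set of unit vectors \cite{DGS}. Since $\frac{3}{34} > 0.0481$, it follows that
\[
0.0036\, N^2 \leq \sum_{H, H'} f(t_{H H'}) = 0.9555\, N + \sum_{H \neq H'} F_{H H'}.
\]
Now average, using $\E N^2 \geq (\E N)^2$ and Proposition \ref{prop:pairs}. We get
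\[
0.0036\, \mu \nu \leq 0.9555.
\]
Finally, the midpoint rule on two subintervals underestimates the integral of a convex function, so
\[
\nu = \int_{0.3}^{0.4} (1 - \tau^2)^{-16.5}\, d\tau \geq 0.05\, (6.30 + 12.18) = 0.924.
\]
Therefore $\mu < 290$.
\end{pf}


\subsection{Induction on the dimension}\label{subsec:induction}


For $n \geq 33$, with $k = (n - 3) / 2$ as always, define
\[
\rho_n = \max \left\{ 1.956 \cdot 0.94607^k,\ 2.196 \cdot 0.94004^k,\ 2.465 \cdot 0.93333^k \right\},
\]
\[
\delta_n = 250 \cdot 1.3249^{-\frac{n - 2}{2}}.
\]


\begin{prop}\label{prop:induction}
For $n \geq 33$ we have $\mu_n \leq \rho_n \mu_{n - 1} + \delta_n$.
\end{prop}


\begin{pf}
Take $I = [0.55, 0.59]$, $\theta = 0.498$, and $F = c + \theta$. Condition (A1) is clear. For $s, s' \in I$ we have $s s' > 0.3$ and $s^2 + s'^2 < 0.7$. If $c \geq \frac12$ and $D(c) > 0$, then \eqref{eq:ratio} and $k \geq 15$ give
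\[
\left( \frac{D(-c)}{D(c)} \right)^k \geq \left( \frac{\frac34 + s^2 + s'^2 + s s'}{\frac34 + s^2 + s'^2 - s s'} \right)^k \geq \left( \frac{1.75}{1.15} \right)^{15} > 500.
\]
Since $c > \theta$ and $(c + \theta) / (c - \theta) \leq 499$, condition (A2) holds. So does (A3), because $-0.302 + 1.498 / 500 < -\frac{1}{20}$. Thus $F$ is admissible.

Put $\varphi(s) = \sqrt{\theta - s^2}$ for $s \in I$. We have $\theta - s s' \geq \varphi(s) \varphi(s')$, since the difference of the squares of the two sides is $\theta (s - s')^2$. Hence, by \eqref{eq:gram},
\[
\sum_{H, H'} (c_{H H'} + \theta) = \Big| \sum_H p_H \Big|^2 + \sum_{H, H'} (\theta - s_H s_{H'}) \geq \Big( \sum_H \varphi(s_H) \Big)^2.
\]
The terms with $H = H'$ on the left add up to $(1 + \theta) N$. Average this inequality, and apply the Cauchy--Schwarz inequality, \eqref{eq:first-moment}, and Proposition \ref{prop:pairs}. Since $K(0) > 0$, we obtain
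\begin{equation}\label{eq:second-moment}
\mu^2 J^2 \leq (1 + \theta) \mu \nu + \mu\, \mu_{n - 1} K(0), \qquad J = \int_I \varphi(s) (1 + s^2)^{k + \frac12}\, ds.
\end{equation}

It remains to estimate two ratios. First, $\varphi^2 \geq 0.1499$ on $I$, and by convexity $\nu \geq 0.04\, (1 + 0.57^2)^{(n - 2) / 2}$. So
\[
\frac{(1 + \theta) \nu}{J^2} \leq \frac{1.498}{0.1499\, \nu} \leq \delta_n.
\]
Second, $K(0) = \theta \int_I \int_I (1 + s^2 + s'^2)^k\, ds\, ds'$. Writing $a = s^2$ and $a' = s'^2$, we see that $K(0) / J^2$ is at most the maximum of
\[
R(a, a') = \frac{\theta}{\sqrt{(\theta - a)(1 + a)(\theta - a')(1 + a')}} \left( \frac{1 + a + a'}{(1 + a)(1 + a')} \right)^k
\]
over $a, a' \in [0.3025, 0.3481]$. The function $\log R$ is convex in each variable separately, because
\[
\frac{\partial^2 \log R}{\partial a^2} = \frac{k + \frac12}{(1 + a)^2} - \frac{k}{(1 + a + a')^2} + \frac{1}{2 (\theta - a)^2} > 0.
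\]
The maximum is therefore attained at a corner of the square. The values of $R$ at $(0.3025, 0.3025)$, $(0.3025, 0.3481)$, and $(0.3481, 0.3481)$ are bounded by the three numbers in the definition of $\rho_n$, in that order. Hence $K(0) \leq \rho_n J^2$, and dividing \eqref{eq:second-moment} by $\mu J^2$ proves the proposition.
\end{pf}


\begin{proof}[Proof of Theorem \ref{thm:density}]
Start from $\mu_{32} \leq 290$ and apply Proposition \ref{prop:induction} eight times. Every entry in the following table is an upper bound.
\[
\begin{array}{c|cccccccc}
n & 33 & 34 & 35 & 36 & 37 & 38 & 39 & 40 \\ \hline
\rho_n & 0.88 & 0.85 & 0.82 & 0.80 & 0.77 & 0.75 & 0.73 & 0.71 \\
\delta_n & 3.2 & 2.8 & 2.5 & 2.2 & 1.9 & 1.6 & 1.4 & 1.3 \\
\mu_n & 259 & 223 & 186 & 151 & 119 & 91 & 68 & 50
\end{array}
\]
For $n > 40$ we have $\rho_n \leq 0.71$ and $\delta_n \leq 1.3 \cdot (0.87)^{n - 40}$. Since
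\[
\frac{0.71 \cdot 50}{0.87} + 1.3 < 50,
\]
the theorem follows by induction.
\end{proof}


\section{Chambers}\label{sec:chambers}


Let $W$ be the subgroup of $\Gam$ generated by its reflections. A \emph{chamber} is the closure of a component of the complement of the mirrors. Fix a chamber $P$ and let $S$ be its stabilizer in $\Gam$. Then $P$ is a convex polyhedron, possibly with infinitely many sides, whose dihedral angles are at most $\pi / 2$. It is a strict fundamental domain for $W$, and $\Gam = W \rtimes S$ \cite{Vinberg-survey}.

One application of the divergence theorem gives the familiar inequality $\area(\partial P) \geq (n - 1) \vol(P)$ when $P$ has finite volume. We apply it a second time, on the facets, to take advantage of the acute angles.


\begin{prop}\label{prop:chamber}
If $S$ is elementary, then $\mu(\Gam) \geq \sqrt 2\, (n - 3)$.
\end{prop}


\begin{pf}
There is a subgroup $S_1$ of finite index in $S \cap \Gam_0$ that fixes a point in the closure of $P$ in $\HH^n \cup \partial \HH^n$. Indeed, if $S$ is finite we take $S_1$ trivial, and otherwise we use one of the at most two limit points of $S$. Represent this point by a timelike or null vector $o$ for which $u(x) = -\ip{o}{x}$ is positive on $\HH^n$.

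Let $V$ be the volume of $S_1 \bs P$ and $A$ the area of its boundary. The manifold $Y$ is tiled by isometric copies of $(S \cap \Gam_0) \bs P$, and each mirror has chambers on both sides. Therefore $\mu(\Gam) = A / V$. Two points of $P$ are $\Gam$-equivalent only if they are $S$-equivalent, so the map $S_1 \bs P \to Y$ has fibers of bounded size. By the remark following Lemma \ref{lem:one-pair}, the codimension two faces, or \emph{ridges}, of $S_1 \bs P$ have finite total volume. All sums and integrals below are taken modulo $S_1$.

On a totally geodesic subspace of dimension $d$, the restriction of $u$ satisfies $\Delta u = d u$ and $|\nabla u| \leq u$. For a facet $G$ with inward unit normal $e_G$, the outward derivative of $u$ along $G$ is $b_G = \ip{o}{e_G}$, and $0 \leq b_G \leq u$ on $G$.

Suppose that two facets $G, G'$ meet along a ridge $Z$ at angle $\gamma \leq \pi / 2$. The projection of $o$ to the Euclidean plane spanned by $e_G$ and $e_{G'}$ lies in the wedge of angle $\gamma$ cut out by $P$. Let $\beta$ be its length, and let $\alpha$ and $\alpha'$ be the angles it makes with the sides corresponding to $G$ and $G'$. Then $\alpha + \alpha' = \gamma$ and $b_G = \beta \sin \alpha$. The outward derivative of $u|_G$ along $Z$ is $\beta \cos \alpha$. Also $\beta \leq u$ on $Z$, since $\beta$ is the length of the component of $\nabla u$ normal to $Z$.

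We apply the divergence theorem to $\nabla u / u$ on $P$, and to $b_G \nabla u / u^2$ and $\nabla u / u$ on the facets, where now the gradient is taken within $G$. These fields are unchanged when $o$ is rescaled, so they are $S_1$-invariant. They are bounded and have bounded divergence, and the domains and their boundaries have finite volume. Cutting off by compactly supported functions whose gradients tend uniformly to zero then shows that there is no contribution from infinity. The three divergences are, respectively, at least $n - 1$, at least $(n - 3) b_G / u$, and at most $n - 1$. Hence
\begin{align*}
(n - 1) V &\leq \sum_G \int_G \frac{b_G}{u}, \\
(n - 3) \sum_G \int_G \frac{b_G}{u} &\leq \sum_Z \int_Z \frac{\beta^2}{u^2} (\sin \alpha \cos \alpha + \sin \alpha' \cos \alpha'), \\
(n - 1) A &\geq \sum_Z \int_Z \frac{\beta}{u} (\cos \alpha + \cos \alpha').
\end{align*}
Finally,
\begin{align*}
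\sin \alpha \cos \alpha + \sin \alpha' \cos \alpha' &= \sin \gamma \cos(\alpha - \alpha') \\
&\leq 2 \sin \frac{\gamma}{2} \cos \frac{\gamma}{2} \cos \frac{\alpha - \alpha'}{2} \\
&= \sin \frac{\gamma}{2}\, (\cos \alpha + \cos \alpha').
\end{align*}
Since $\sin(\gamma / 2) \leq 1 / \sqrt 2$ and $\beta \leq u$, the three inequalities combine to give $(n - 3) V \leq A / \sqrt 2$.
\end{pf}


\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:quotient}]
Let $n \geq 40$. By Theorem \ref{thm:density},
\[
\mu(\Gam) \leq 50 < 37 \sqrt 2 \leq \sqrt 2\, (n - 3).
\]
Proposition \ref{prop:chamber} shows that $S \cong \Gam / W$ is a nonelementary discrete subgroup of $\Isom(\HH^n)$. It therefore contains a nonabelian free group. In particular, $\Gam \neq W$.
\end{proof}


\begin{rem}
Rizzi constructs hyperbolic manifolds whose isometry group is transitive on the ends starting from Coxeter polytopes, and notes that Prokhorov's theorem confines the method to $n \leq 995$ \cite{Rizzi}. Chen and Rizzi ask whether suitable polytopes with one ideal vertex exist for $n \geq 5$ \cite[Question 1.2]{Chen--Rizzi}. By Theorem \ref{thm:main}, only $n \leq 39$ need be considered.
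\end{rem}


We have no reason to think that the constant $40$ is sharp. For compact or arithmetic polytopes Vinberg's bound is better, and our argument does not decide whether finite volume polytopes with ends exist for $30 \leq n \leq 39$. Kernels of higher degree, or a version of Proposition \ref{prop:chamber} using faces of higher codimension, may close part of this range.

There is a limit to such improvements. Conway showed that the chamber for the even unimodular Lorentzian lattice of rank $26$ has as its symmetry group the affine isometry group of the Leech lattice, which is virtually abelian \cite{Conway}. Theorem \ref{thm:quotient} is therefore false for $n = 25$, and the least dimension from which it always holds lies between $26$ and $40$.


\end{document}
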